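\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PFR}{\textsf{PFR}}
\newcommand{\LPN}{\mathsf{LPN}}
\newcommand{\poly}{\mathsf{poly}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Std}{Std}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Algorithmic Polynomial Freiman--Ruzsa Theorems Without Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We remove the membership oracle from the algorithmic polynomial Freiman--Ruzsa theorem. Given only uniform samples from a set $A\subseteq\F_2^n$ with $|A+A|\le K|A|$, we find in time $n^{O(\log K)}$ a subspace of size at most $|A|$ of which $K^{O(1)}$ translates cover $A$. More generally, $O(n^d)$ samples give a covering by $2^{O(dK^{1/d})}$ translates. This trade-off is optimal if learning parities with low noise is hard: for fixed $K$ and $d\le\frac17\log K$, no polynomial-time algorithm with $n^{d+1-\varepsilon}$ samples attains $2^{dK^{1/d}/15}$. The algorithm rests on a sharp extension of the Freiman--Ruzsa theorem from the affine span to the degree-$d$ Zariski closure.
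\end{abstract}

\section{Introduction}

A set $A\subseteq\F_2^n$ has \emph{doubling at most $K$} if $|A+A|\le K|A|$. By the Freiman--Ruzsa theorem in its sharp form \cite{Ruz,GT,EZ}, such a set fills a $2^{-O(K)}$ fraction of its affine span. Marton predicted that the loss becomes polynomial when several translates of a subspace are allowed. This is now the polynomial Freiman--Ruzsa (\PFR) theorem of Gowers, Green, Manners, and Tao.

Call a subspace $V\le\F_2^n$ an \emph{$M$-cover} of $A$ if $|V|\le|A|$ and at most $M$ translates of $V$ cover $A$. Throughout, $A$ is nonempty, $n,K\ge2$, and logarithms are to base $2$.

\begin{theorem}[Combinatorial \PFR\ \cite{GGMT}]\label{thm:pfr}
Every $A\subseteq\F_2^n$ with doubling at most $K$ has a $2K^{12}$-cover, and hence a $K^{13}$-cover.
\end{theorem}

\subsection{Algorithmic \PFR\ without queries}

Arunachalam, Castro-Silva, Dutt, and Gur \cite{ACDG} showed how to find a $K^{O(1)}$-cover in polynomial time when $K$ is constant (see also \cite{CBADG}). Arunachalam, Dutt, Grewal, and Gupte \cite{ADGG} then obtained running time $\poly(n,K)$. These algorithms need two kinds of access to $A$: uniform samples, and queries to a membership oracle.

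From samples alone one can approximate the span of $A$, which gives only a $2^{O(K)}$-cover. On the negative side, Peng \cite{Peng} showed that a closely related covering problem is hard from samples alone, assuming that learning parities with noise ($\LPN$) is hard at a constant noise rate.

Our main result is that, for constant $K$, the membership oracle is unnecessary for polynomial time. All our algorithms are given $n$ and $K$, and specify their output by a basis.

\begin{theorem}[Algorithmic \PFR\ without queries]\label{thm:main}
Let $A\subseteq\F_2^n$ have doubling at most $K$. There is a randomized algorithm that uses only uniform samples from $A$, runs in time $n^{O(\log K)}$, and returns a $K^{O(1)}$-cover of $A$ with probability at least $2/3$.
\end{theorem}

This is one end of a trade-off whose other end, $d=1$, corresponds to taking the span.

\begin{theorem}[Samples versus covering number]\label{thm:tradeoff}
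Let $A\subseteq\F_2^n$ have doubling at most $K$, and let $d\ge1$ be an integer. There is a randomized algorithm that uses $200\binom n{\le d}=O(n^d)$ samples and no queries, runs in time $\poly(n^d,2^{dK^{1/d}})$, and returns a $2^{O(dK^{1/d})}$-cover of $A$ with probability at least $2/3$. The implied constants are absolute.
\end{theorem}

A second algorithm gives a subexponential covering in time that does not depend on $K$.

\begin{theorem}[Polynomial time for every $K$]\label{thm:polytime}
For every $\varepsilon>0$ there is an $n^{O_\varepsilon(1)}$-time randomized algorithm that, given any $K$ and only uniform samples from a set $A\subseteq\F_2^n$ with doubling at most $K$, returns a $2^{O_\varepsilon(K^\varepsilon)}$-cover of $A$ with probability at least $2/3$.
\end{theorem}

\paragraph{Optimality.}
Theorem~\ref{thm:main} spends more time and samples than the algorithms that make queries. We show that this cost is unavoidable if $\LPN_\beta$, the problem $\LPN$ in dimension $k$ with noise rate $k^{-\beta}$, is hard (see Definition~\ref{def:lpn}).

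\begin{theorem}[Lower bounds]\label{thm:lower}
Fix $0<\beta<1$. Consider algorithms that succeed with probability at least $2/3$ on every $A\subseteq\F_2^n$ with doubling at most $K$.
\begin{enumerate}
\item[(a)] Suppose $\LPN_\beta$ is polynomially hard. Fix $K$ and an integer $1\le d\le\frac17\log K$. No polynomial-time algorithm finds a $2^{dK^{1/d}/15}$-cover using $o(n^{\beta(d+1)})$ samples and no queries.
\item[(b)] Suppose $\LPN_\beta$ is $2^{k^\gamma}$-hard, where $0<\gamma<1$, and fix $C\ge1$. There are $c,\kappa,K_0>0$ such that, for all large $n$ and all $K_0\le K\le2^{n^\kappa}$, finding a $K^C$-cover from samples and at most $n^\gamma/2$ queries takes time at least $n^{c\log K}$.
\end{enumerate}
\end{theorem}

Suppose that $\LPN_\beta$ is polynomially hard for every $\beta<1$. Then, for fixed $K$ and $d\le\frac17\log K$, the best covering number attainable in polynomial time from $O(n^s)$ samples is
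\[
2^{\Theta(dK^{1/d})}\qquad\text{for every }s\in[d,d+1).
\]
Part (a) also shows that $K^\varepsilon$ in Theorem~\ref{thm:polytime} cannot be replaced by $K^{o(1)}$. Part (b) shows that the exponent in Theorem~\ref{thm:main} has the right order, even for growing $K$. The $\Omega(n^2)$ query bound of \cite{ACDG} does not conflict with our results, as it is proved for algorithms that see $A$ only through queries.

\subsection{Low-degree closures and approximate homomorphisms}

The \emph{degree-$d$ closure} $\cl_d(A)$ is the common zero set of all polynomials of degree at most $d$ that vanish on $A$. Since $\cl_1(A)$ is the affine span, the case $d=1$ of the next theorem is the Freiman--Ruzsa theorem, up to the constant in the exponent.

\begin{theorem}[Freiman--Ruzsa in degree $d$]\label{thm:closure}
If $A\subseteq\F_2^n$ has doubling at most $K$, then $|\cl_d(A)|\le2^{55dK^{1/d}}|A|$ for all $d\ge1$. For $d\le\frac17\log K$, the constant $55$ cannot be replaced by $1/15$.
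\end{theorem}

It also follows from Theorem~\ref{thm:main} that the decomposition of approximate homomorphisms, computed with queries in \cite{ACDG}, can be learned from random examples.

\begin{corollary}\label{cor:hom}
Let $f:\F_2^m\to\F_2^n$ be such that $f(x)+f(y)+f(x+y)$ takes at most $K$ values. From pairs $(x,f(x))$ with $x$ uniform, one can find in time $(m+n)^{O(\log K)}$, with probability at least $2/3$, a linear map $g$ with $|\mathrm{Im}(f+g)|\le K^{O(1)}$.
\end{corollary}

\subsection{Technical overview}

\paragraph{Replacing the set by its closure.}
We cannot test membership in $A$, but linear algebra tests membership in the closure $Z$ of our samples. This is the linearization idea of Arora and Ge \cite{AG}. After $O(n^d)$ samples, $Z$ contains half of $A$. We show that $Z$ has small doubling and that it can be sampled uniformly. To sample it, we fix a random linear hash value and reconstruct the points above it one coordinate at a time. We then run the algorithm of \cite{ADGG} on $Z$ as a black box.

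\paragraph{Bounding the closure.}
Both claims about $Z$ need a bound on closures. Nie and Wang \cite{NW} and Golovnev et al.\ \cite{GGHNY} bound the closure of a set in terms of its cardinality. Applying such a bound modulo the subspace of Theorem~\ref{thm:pfr} would give $K^{13/d}$ in place of $K^{1/d}$. To get the sharp power we use the doubling hypothesis a second time. Standard monomials turn sets into down-sets without enlarging sumsets. We then shift these down-sets, as Green and Tao \cite{GT} did in their study of the span.

\paragraph{Hard instances.}
Grouping $\LPN$ samples and freezing their noise into a set already appears in \cite{Peng}; see also \cite{CDV} for mixtures of subspaces. We use low noise so that, among $o(n^{\beta(d+1)})$ groups of $r$ labels, none is likely to have more than $d$ errors. The resulting set has doubling about $r^{2d}$, because two noisy points can be added, and this would give only $K^{1/(2d)}$. We therefore attach a second $\LPN$ instance to the noisy points alone. Their sums then become negligible in number, and the doubling drops to about $r^d$.

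\paragraph{Future directions.}
We have not optimized the covering exponent in Theorem~\ref{thm:main}. We also do not know whether the time in Theorem~\ref{thm:tradeoff} can be reduced to $n^{O(d)}$ for all $K$. The exponent we obtain in Theorem~\ref{thm:polytime} is exponential in $1/\varepsilon$.

\section{Preliminaries}

\subsection{Additive combinatorics}

We write $A/V$ for the image of $A$ in $\F_2^n/V$, and $\binom r{\le a}=\sum_{i\le a}\binom ri$. Recall that $\binom r{\le a}\le(er/a)^a$ for real $0<a\le r$. The following is a form of Ruzsa's covering lemma.

\begin{lemma}\label{lem:heavy}
If $A$ has doubling at most $K$ and a coset of $V$ contains at least $\alpha|A|$ points of $A$, then $|A/V|\le K/\alpha$.
\end{lemma}

\begin{proof}
Translate these points by one element of $A$ from each coset that $A$ meets. The translates are disjoint subsets of $A+A$.
\end{proof}

We identify vectors with subsets of $[n]$, so that addition is symmetric difference. A family $D$ is a \emph{down-set} if it is closed under taking subsets. It is \emph{shifted} if it is closed under replacing an element of a member by a smaller element outside that member. We write $D^{\le d}$ for the members of size at most $d$. The next lemma is standard (cf.\ \cite{GT,EZ}).

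\begin{lemma}[Shifting]\label{lem:shift}
For down-sets $D,E$ there are shifted down-sets $D_*,E_*$, with as many members of each size as $D,E$ respectively, such that $|D_*+E_*^{\le d}|\le|D+E^{\le d}|$.
\end{lemma}

\begin{proof}
Fix $i<j$ and partition $\F_2^n$ into pairs $\{x,x+e_i+e_j\}$. Given $S$, form $S'$ as follows: whenever a pair contains exactly one point of $S$, move it to the member of the pair with $x_j=0$.

We have $S_1'+S_2'\subseteq(S_1+S_2)'$. Indeed, if $x\in S_1'$ and $y\in S_2'$, then the pair of $x+y$ meets $S_1+S_2$, which suffices when $(x+y)_j=0$. Otherwise, say, $x_j=1$. Then the whole pair of $x$ lies in $S_1$, so the whole pair of $x+y$ lies in $S_1+S_2$.

Let $S_{ab}$ be the section of $S$ with $(x_i,x_j)=(a,b)$. If $S$ is a down-set, the operation fixes $S_{00}$ and $S_{11}$, and replaces $S_{10},S_{01}$ by their union and intersection. So it preserves down-sets and the number of members of each size, and it commutes with $S\mapsto S^{\le d}$. Apply it to $D$ and $E$ simultaneously, for as long as some choice of $i<j$ changes one of them. The sum of all elements of all members decreases, so the process ends with both families shifted.
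\end{proof}

\subsection{Closures and standard monomials}

For $I\subseteq[n]$ put $x^I=\prod_{i\in I}x_i$, and let $\nu_d(x)=(x^I)_{|I|\le d}$. The \emph{Hilbert function} $h_d(S)$ is the dimension of the span of $\nu_d(S)$. By duality, $x\in\cl_d(S)$ if and only if $\nu_d(x)$ lies in this span. Membership in $\cl_d(S)$ can thus be decided in time $\poly(|S|,n^d)$.

Composing with a linear map does not increase the degree of a polynomial. Hence $h_d$ and $\cl_d$ do not depend on the choice of basis, and
\begin{equation}\label{eq:image}
\pi(\cl_d(S))\subseteq\cl_d(\pi(S))\qquad\text{for every linear map }\pi.
\end{equation}

Give $I$ the \emph{weight} $\sum_{i\in I}(2^n+2^{i-1})$. Distinct sets have distinct weights, and smaller sets are lighter. Let $\Std(S)$ be the family of sets $I$ such that $x^I$, as a function on $S$, is not a linear combination of lighter monomials. The next lemma uses familiar leading-term arguments.

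\begin{lemma}\label{lem:std}
The following hold for subsets of $\F_2^n$.
\begin{enumerate}
\item[(i)] $\Std(S)$ is a down-set of size $|S|$, it is increasing in $S$, and $|\Std(S)^{\le d}|=h_d(S)$.
\item[(ii)] $\Std(\cl_d(S))^{\le d}=\Std(S)^{\le d}$.
\item[(iii)] $\Std(P)+\Std(Q)\subseteq\Std(P+Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomials indexed by $\Std(S)$ form the greedy basis of the functions on $S$, which gives both counts in (i). A linear relation on a set holds on its subsets, which gives monotonicity. If $x^I$ is a combination of lighter monomials and $i\notin I$, multiplying by $x_i$ shows the same for $x^{I\cup\{i\}}$. So $\Std(S)$ is a down-set. Part (ii) holds because the monomials of degree at most $d$ satisfy the same relations on $S$ and on $\cl_d(S)$.

For (iii), write $\langle\mu,I\rangle=\sum_x\mu(x)x^I$ for $\mu:\F_2^n\to\F_2$. By duality, $I\in\Std(S)$ if and only if some $\mu$ supported on $S$ has $\langle\mu,I\rangle=1$ and $\langle\mu,I'\rangle=0$ for all lighter $I'$. Take such witnesses $\mu,\mu'$ for disjoint sets $I\in\Std(P)$ and $J\in\Std(Q)$. Their convolution is supported on $P+Q$. Expanding $\prod_{i\in U}(x_i+y_i)$ gives
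\[
\langle\mu*\mu',U\rangle=\sum_{I'\subseteq U}\langle\mu,I'\rangle\,\langle\mu',U\setminus I'\rangle .
\]
In a nonzero term, $I'$ is at least as heavy as $I$, and $U\setminus I'$ is at least as heavy as $J$. So the sum is $0$ when $U$ is lighter than $I\cup J$, and is $1$ when $U=I\cup J$. Thus $I\cup J\in\Std(P+Q)$. For general $I,J$, apply this to $I\setminus J$ and $J\setminus I$.
\end{proof}

\subsection{Learning algorithms and hardness}

\begin{theorem}[{\cite[Theorem 1.2]{ADGG}}]\label{thm:adgg}
There is an absolute constant $C_0$ and a randomized algorithm that, given uniform samples from and membership queries to a nonempty set $Z\subseteq\F_2^n$ with doubling at most $K$, returns a $K^{C_0}$-cover of $Z$ with probability at least $1-\delta$, in time $\poly(n,K,\log(1/\delta))$.
\end{theorem}

\begin{definition}\label{def:lpn}
The problem $\LPN$ with dimension $k$ and noise rate $\eta$ is to distinguish uniform elements of $\F_2^{k+1}$ from samples $(x,s\cdot x+e)$. Here $s\in\F_2^k$ is uniform and shared by all samples, while $x\in\F_2^k$ is uniform and $e\sim\mathrm{Ber}(\eta)$, independently in each sample. We say that $\LPN_\beta$ is \emph{$T(k)$-hard} if, for all large $k$, no circuit of size $T(k)$ has advantage at least $1/k$ when $\eta=k^{-\beta}$. It is \emph{polynomially hard} if this holds for every polynomial $T$.
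\end{definition}

Low-noise $\LPN$ is a common cryptographic assumption; the rate $k^{-1/2}$ goes back to Alekhnovich \cite{Ale}. We use it only in Section~\ref{sec:lower}.

\section{Algorithmic lemmas}

\subsection{Closures of sets with small doubling}

We first treat small sets, and then reduce to them using Theorem~\ref{thm:pfr}.

\begin{lemma}\label{lem:small}
Let $P,Q\subseteq\F_2^n$ be nonempty, with $|P|,|Q|\le K^{13}$ and $|P+Q|\le K|P|$. Then $|\cl_d(Q)|\le2^{55dK^{1/d}}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:shift} to $\Std(P)$ and $\Std(\cl_d(Q))$. By Lemma~\ref{lem:std}, we obtain shifted down-sets $D,E$ with
\[
|D|\le K^{13},\qquad|E|=|\cl_d(Q)|,\qquad|E^{\le d}|\le K^{13},\qquad|D+E^{\le d}|\le K|D|.
\]
Put $\lambda=K^{1/d}$, $w=13d$, $R=\lceil w\lambda\rceil$ and $s=w+\lfloor(w+d)\lambda\rfloor+1$.

Every member of $D$ has fewer than $w$ elements greater than $R$. Otherwise $D$ would contain the empty set and all $w$-subsets of $[R]$, so that $|D|>\binom Rw\ge\lambda^w=K^{13}$.

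We claim that every member of $E$ has fewer than $d$ elements greater than $R+s$. If not, $E$ contains all $d$-subsets of $W=\{R+1,\dots,R+s\}$. Consider the pairs $(I,J)$ with $I\in D$, $J\subseteq W\setminus I$ and $|J|=d$. There are at least $|D|\binom{s-w}d$ of them. The union $I\cup J$ lies in $D+E^{\le d}$. It has at most $w+d$ elements in $W$, so it arises from at most $\binom{w+d}d$ pairs. Since $s-w>(w+d)\lambda$, we get the contradiction
\[
K\ge\binom{s-w}d\Big/\binom{w+d}d\ge\Big(\frac{s-w}{w+d}\Big)^d>\lambda^d=K.
\]

Thus each member of $E$ is the union of a subset of $[R+s]$ and a member of $E^{\le d}$. So $\log|E|\le R+s+13d\log\lambda\le42d\lambda+13d\lambda$.
\end{proof}

\begin{lemma}[Closures of linear images]\label{lem:cosets}
Let $A$ have doubling at most $K$, and let $H$ be a $K^{13}$-cover of $A$. For every linear map $\pi:\F_2^n\to\F_2^j$, the set $\cl_d(\pi(A))$ meets at most $2^{55dK^{1/d}}$ cosets of $\pi(H)$.
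\end{lemma}

\begin{proof}
Let $\bar\pi$ be $\pi$ followed by the quotient by $\pi(H)$, and put $Q=\bar\pi(A)$. Then $|Q|\le K^{13}$. For $i\ge1$, let $P_i\subseteq Q$ be the set of points with at least $i$ preimages in $A$. Every point of $P_i+Q$ has at least $i$ preimages in $A+A$, so
\[
\sum_i|P_i+Q|\le|A+A|\le K|A|=K\sum_i|P_i|.
\]
Hence $|P_i+Q|\le K|P_i|$ for some nonempty $P_i$, and Lemma~\ref{lem:small} bounds $|\cl_d(Q)|$. By \eqref{eq:image}, the quotient map sends $\cl_d(\pi(A))$ into $\cl_d(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
For the upper bound, take $\pi$ to be the identity and use $|H|\le|A|$.

Now let $d\le\frac17\log K$, so that $K^{1/d}\ge128$. Put $r=\lfloor dK^{1/d}/6\rfloor$, which is at least $20d$. Then
\begin{equation}\label{eq:r}
\binom r{\le d}\le\Big(\frac e6\Big)^dK\le\frac K2,\qquad
\binom r{\le2d}\le(10e)^{r/10}\le2^{r/2},\qquad
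\frac r2-1\ge\frac{dK^{1/d}}{15}.
\end{equation}
Let $A\subseteq\F_2^r$ consist of the vectors with at most $d$ nonzero coordinates. Its doubling is at most $|A|\le K$. A nonzero multilinear polynomial of degree at most $d$ equals $1$ at the indicator vector of any of its minimal monomials, so it does not vanish on $A$. Thus $\cl_d(A)=\F_2^r$, and $|\cl_d(A)|\ge2^{r/2}|A|$.
\end{proof}

The algorithm for Theorem~\ref{thm:polytime} needs one more estimate.

\begin{lemma}\label{lem:directions}
Let $j\ge1$, let $v_1,\dots,v_\ell$ be linearly independent, and suppose $Y_a+\{0,v_a\}\subseteq\cl_j(Y)$ for each $a$. Then $\sum_ah_{j-1}(Y_a)\le2j\,h_j(Y)$.
\end{lemma}

\begin{proof}
Choose coordinates with $v_a=e_a$, so that $\Std(\{0,v_a\})=\{\emptyset,\{a\}\}$. By Lemma~\ref{lem:std}, the map $I\mapsto I\cup\{a\}$ sends $\Std(Y_a)^{\le j-1}$ into $\Std(Y)^{\le j}$. It is at most two-to-one, so $a$ belongs to at least $h_{j-1}(Y_a)/2$ members of $\Std(Y)^{\le j}$. Each member has at most $j$ elements.
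\end{proof}

\subsection{Learning and sampling the closure}

The next lemma extends the localization step of \cite{ACDG} to higher degree.

\begin{lemma}\label{lem:learn}
Let $\mu$ be a distribution on $X\subseteq\F_2^n$, and let $S$ consist of $N$ independent samples from $\mu$. The expected $\mu$-measure of $X\setminus\cl_d(S)$ is at most $h_d(X)/N\le\binom n{\le d}/N$.
\end{lemma}

\begin{proof}
Let $p_i$ be the probability that sample $i+1$ lies outside the closure of the first $i$ samples. The sequence $p_i$ is nonincreasing. Each such event raises the Hilbert function of the sample by one. Hence $Np_N\le\sum_{i<N}p_i\le h_d(X)$.
\end{proof}

\begin{lemma}[Sampling the closure]\label{lem:sample}
Let $A$ have doubling at most $K$, and put $M=2^{\lceil55dK^{1/d}\rceil}$. Suppose we are given $S\subseteq A$ such that $Z=\cl_d(S)$ has $|Z|\ge|A|/2$. After a polynomial-time random setup that succeeds with probability at least $15/16$, we can generate independent points within total variation distance $\xi$ of uniform on $Z$, each in time $\poly(|S|,n^d,M,\log(1/\xi))$.
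\end{lemma}

\begin{proof}
The setup chooses a uniformly random invertible linear map $g$ of $\F_2^n$. Let $\pi_j(x)$ be the first $j$ coordinates of $gx$, and put $Z_j=\cl_d(\pi_j(S))$. We can test membership in each $Z_j$. By \eqref{eq:image} we have $\pi_j(Z)\subseteq Z_j$, and $Z_n=gZ$.

A \emph{trial at level $m$} proceeds as follows.
\begin{enumerate}
\item Choose $y\in\F_2^m$ uniformly, and let $\Lambda_m=\{y\}\cap Z_m$.
\item For $j=m+1,\dots,n$, compute $\Lambda_j=(\Lambda_{j-1}\times\F_2)\cap Z_j$. Abort if $|\Lambda_j|>M$.
\item Choose $i\in[M]$ uniformly. If $\Lambda_n$ has an $i$th element, return its preimage under $g$.
\end{enumerate}
Unless the trial aborts, $g^{-1}\Lambda_n=\{z\in Z:\pi_m(z)=y\}$. The sampler performs $\lceil32M\ln(1/\xi)\rceil$ trials at each of the levels $n,n-1,\dots,1$, in this order. It outputs the first point returned, or an arbitrary point if there is none.

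For the analysis, let $H$ be a $K^{13}$-cover of $A$ and put $m^*=\min(n,\dim H+4)$. Each nonzero vector lies in $\ker\pi_{m^*}$ with probability at most $2^{-m^*}$, and never does if $m^*=n$. So $\pi_{m^*}$ is injective on $H$ with probability at least $15/16$. Assume that it is.

Let $m^*\le m\le j$. By Lemma~\ref{lem:cosets}, $Z_j$ meets at most $M$ cosets of $\pi_j(H)$. Each of these cosets has at most one point whose first $m$ coordinates equal $y$. So a trial at level $m\ge m^*$ never aborts, and returns each $z\in Z$ with probability exactly $1/(2^mM)$. At level $m^*$ it returns some point with probability
\[
\frac{|Z|}{2^{m^*}M}\ge\frac{|A|/2}{16|H|M}\ge\frac1{32M}.
\]
Thus the sampler stops at a level $m\ge m^*$ with probability at least $1-\xi$. Conditioned on this, its output is uniform on $Z$.
\end{proof}

\section{Proof of the algorithmic theorems}

Throughout this section $H$ is a $K^{13}$-cover of $A$. It is used only in the analysis.

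\subsection{Algorithmic \PFR\ from samples}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Put $M=2^{\lceil55dK^{1/d}\rceil}$. Let $T=\poly(n,M)$ bound the running time in Theorem~\ref{thm:adgg} for doubling $2M^2$ and $\delta=1/100$. The algorithm has three steps.
\begin{enumerate}
\item Draw $200\binom n{\le d}$ samples from $A$, and let $Z$ be their degree-$d$ closure.
\item Run Theorem~\ref{thm:adgg} on $Z$ with these parameters, for at most $T$ steps, to obtain a subspace $W$. Answer its queries by linear algebra, and supply its samples by Lemma~\ref{lem:sample} with $\xi=1/(100T)$.
\item Output a subspace $V\le W$ of index $\min(M,|W|)$.
\end{enumerate}

By Lemma~\ref{lem:learn} and Markov's inequality, $|A\cap Z|\ge|A|/2$ with probability at least $99/100$. Assume this holds. Since $Z\subseteq\cl_d(A)$, Lemma~\ref{lem:cosets} shows that $Z$ meets at most $M$ cosets of $H$. Therefore
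\[
|Z|\le M|A|\qquad\text{and}\qquad|Z+Z|\le M^2|H|\le2M^2|Z|.
\]
So Theorem~\ref{thm:adgg} applies. The simulated samples can be coupled with exactly uniform ones, except with probability $1/16+T\xi$. Altogether, $W$ is a $(2M^2)^{C_0}$-cover of $Z$ with probability at least $1-3/100-1/16>2/3$.

In that case $|W|\le M|A|$, so $|V|\le|A|$. Some coset of $W$ contains at least $|A|/(2(2M^2)^{C_0})$ points of $A$. By Lemma~\ref{lem:heavy} and $K\le M$,
\[
|A/V|\le M|A/W|\le2KM(2M^2)^{C_0}=2^{O(dK^{1/d})}.
\]
Every step takes time $\poly(n^d,M)$, and only Step 1 accesses $A$.
\end{proof}

If $|A|$ is known, Step 1 needs only $200K^{13}\binom{\lfloor\log|A|\rfloor}{\le d}$ samples. This is because each coset of $H$ has Hilbert function $\binom{\dim H}{\le d}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d=\lceil\log K\rceil$ in Theorem~\ref{thm:tradeoff}. Then $dK^{1/d}\le4\log K$.
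\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Let $\Gamma$ be the graph of $f$. The set $\Gamma+\Gamma$ has at most $K$ points above each $x\in\F_2^m$, so $\Gamma$ has doubling at most $K$. Theorem~\ref{thm:main} finds an $M$-cover $V$ of $\Gamma$ with $M=K^{O(1)}$.

Let $U$ be the projection of $V$ to $\F_2^m$, and let $V_0=\{y:(0,y)\in V\}$. Since $M$ cosets of $U$ cover $\F_2^m$, we have $|V_0|=|V|/|U|\le M$. Compute a linear map $g$ with $(x,g(x))\in V$ for all $x\in U$. The linear map $(x,y)\mapsto y+g(x)$ sends $V$ into $V_0$, so it sends $\Gamma$ into $M$ cosets of $V_0$. Hence $|\mathrm{Im}(f+g)|\le M^2$.
\end{proof}

\subsection{Polynomial time for every doubling constant}

When $K$ is large, the lists in Lemma~\ref{lem:sample} may be too long to compute. We instead pass to smaller and smaller subsets of $A$, until one lies almost entirely in a coset of a small subspace. Repeated intersection with translates is a device of Katz and Koester \cite{KK} and Schoen \cite{Sch}. Here we intersect with translates of the closure and measure progress by the Hilbert function.

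\begin{proof}[Proof of Theorem~\ref{thm:polytime}]
Put $d=\lceil14/\varepsilon\rceil$ and $\lambda=K^{14/d}\le K^\varepsilon$. Implied constants may depend on $d$, and we seek a $2^{O(\lambda)}$-cover. If $\lambda\ge n$, output $\{0\}$. If $\lambda\le\log n$, then Theorem~\ref{thm:tradeoff} runs in polynomial time. So assume $\log n<\lambda<n$, which gives $K\le n^d$. Define
\[
\rho=\frac1{1000n},\qquad\alpha_0=1,\qquad\alpha_{i+1}=\frac{\rho\alpha_i^2}{4K},\qquad\alpha=\alpha_d=n^{-O(1)}.
\]

A \emph{run} starts with $X_0=A$ and does the following for $i=0,\dots,d-1$.
\begin{enumerate}
\item Draw $100n$ independent pairs from $X_i$, and record the span $V_i$ of their sums.
\item Draw $4\binom n{\le d}/\rho$ samples from $X_i$, and let $Z_i$ be their closure of degree $d-i$.
\item Draw $x,x'\in X_i$, and put $X_{i+1}=\{y\in X_i:y+x+x'\in Z_i\}$.
\end{enumerate}
We sample $X_i$ by rejection from $A$, since we can test whether a point of $A$ lies in $X_i$.

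Write $p(V)=\Pr_{a,a'\in A}[a+a'\in V]$. Call $V$ \emph{useful} if $\dim V\le\dim H+2d\lambda$ and $p(V)\ge\alpha^2/2$. Put $\phi_i=h_{d-i}(X_i/H)$, and call stage $i$ \emph{good} if $|X_i|\ge\alpha_i|A|$ and $\phi_i\le K^{13}\lambda^{-i}$. Stage $0$ is good. Stage $d$ is never good, because a nonempty set has $h_0=1>K^{13}\lambda^{-d}$.

Suppose stage $i<d$ is good, and put $j=d-i$. For a vector $v$, let $X^v=\{y\in X_i:y+v\in\cl_j(X_i)\}$. Let $W$ be spanned by $H$ and all $v$ with $h_{j-1}(X^v/H)>\phi_i/\lambda$. Choose a basis of $W/H$ among these vectors. By \eqref{eq:image}, Lemma~\ref{lem:directions} applies to $X_i/H$ and the corresponding sets $X^v/H$, and gives $\dim(W/H)\le2d\lambda$. There are now two cases.

\emph{Case 1: $\Pr_{x,x'\in X_i}[x+x'\notin W]\le\rho$.} Then $V_i\subseteq W$ with probability at least $9/10$. By Lemma~\ref{lem:learn} in degree $1$ and Markov's inequality, $\Pr_{x,x'}[x+x'\in V_i]\ge1/2$ with probability at least $24/25$. So $V_i$ is useful with probability at least $4/5$.

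\emph{Case 2: $\Pr_{x,x'\in X_i}[x+x'\notin W]>\rho$.} By Lemma~\ref{lem:learn}, $\Pr[x'\notin Z_i]\le\rho/4$. A given sum $v$ arises from at most $|\{y\in X_i:y+v\in Z_i\}|$ pairs with $x'\in Z_i$, and there are at most $K|A|$ sums. Hence
\[
\Pr\big[x'\in Z_i\text{ and }|X_{i+1}|<\alpha_{i+1}|A|\big]\le\frac{K|A|\cdot\alpha_{i+1}|A|}{|X_i|^2}\le\frac\rho4.
\]
Moreover $X_{i+1}\subseteq X^{x+x'}$, so $x+x'\notin W$ implies $\phi_{i+1}\le\phi_i/\lambda$. Thus stage $i+1$ is good with probability at least $\rho/2$.

By downward induction on $i$, with probability at least $(\rho/2)^d$ a run records a useful subspace after visiting only good stages. At a good stage, each sample costs at most $1/\alpha$ draws from $A$ in expectation. By Markov's inequality, we can stop each run after $n^{O(1)}$ steps and lose at most half of this probability. After $n^{O(1)}$ runs, we have recorded a useful subspace with probability at least $9/10$.

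Using $n^{O(1)}$ fresh samples, estimate $p$ to within $\alpha^2/8$ for all recorded subspaces, with total failure probability at most $1/10$. Among those with estimate at least $3\alpha^2/8$, choose $U$ of least dimension. Then $\dim U\le\dim H+2d\lambda$ and $p(U)\ge\alpha^2/4$. Some coset of $U$ contains at least $p(U)|A|$ points of $A$, so Lemma~\ref{lem:heavy} gives
\[
|A/U|\le4K/\alpha^2=n^{O(1)}\le2^{O(\lambda)}.
\]
Any subspace of $U$ of codimension $\min(\dim U,\lceil2d\lambda\rceil)$ is therefore a $2^{O(\lambda)}$-cover of $A$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Some hardness assumption is needed here. There are at most $2^{n(n+K^{13})}$ nonempty unions of at most $K^{13}$ cosets of a subspace. So after $O(n(n+K^{13}))$ samples, with high probability every such union containing the samples contains half of $A$. By Lemma~\ref{lem:heavy}, one whose subspace has least dimension gives a $2K^{14}$-cover. If $\mathsf P=\mathsf{NP}$, it can be found in time $\poly(n,K)$.

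\subsection{Pseudorandom sets with small doubling}

Fix integers $k,r,d\ge1$ and $0\le t\le r$, and put $n=k+r+t$. Fix a noise rate
\begin{equation}\label{eq:eta}
0<\eta\le\min\{2^{-t-1},\,1/(4r)\}.
\end{equation}
Let $p$ be the law of the following pair $(e,e')\in\F_2^r\times\F_2^t$. Draw $e\sim\mathrm{Ber}(\eta)^r$. If $e=0$, draw $e'$ uniformly, and otherwise draw $e'\sim\mathrm{Ber}(\eta)^t$.

Choose uniform matrices $F\in\F_2^{r\times k}$ and $F'\in\F_2^{t\times k}$, and define the invertible linear map
\[
\Phi(x,e,e')=(x,\;Fx+e,\;F'x+e').
\]
Let $\mathcal D_N$ be the law of $N$ points $\Phi(x,e,e')$ that share $F$ and $F'$, where $x\in\F_2^k$ is uniform and $(e,e')\sim p$, independently for each point.

\begin{lemma}\label{lem:sets}
There is a random set $A\subseteq\F_2^n$ that always satisfies
\[
2^{k+t}\le|A|<2^{k+t+1}\qquad\text{and}\qquad\frac{|A+A|}{|A|}\le\binom r{\le d}+\binom r{\le2d}\binom t{\le2d}2^{-t},
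\]
and has the following property. For every $N$, the law of $N$ uniform samples from $A$, averaged over $A$, has total variation distance from $\mathcal D_N$ at most
\[
\Delta(N):=N\big((r\eta)^{d+1}+2^{r-k}\big)+N^22^{-k}.
\]
\end{lemma}

\begin{proof}
Write $|e|$ for the Hamming weight. Let $\Omega$ consist of the pairs $(e,e')$ with $e=0$, together with those with $|e|,|e'|\le d$. The $p$-measure of its complement is at most $2\binom r{d+1}\eta^{d+1}\le(r\eta)^{d+1}$.

Every pair $(0,e')$ has probability $p_0=(1-\eta)^r2^{-t}$. Every other pair has probability at most $\eta(1-\eta)^{r-1}\le p_0$, by \eqref{eq:eta}. For each $\omega\in\Omega$, fix a set $X_\omega\subseteq\F_2^k$ of size $\lfloor2^kp(\omega)/p_0\rfloor$, and choose an independent uniform permutation $\sigma_\omega$ of $\F_2^k$. Define
\[
A=\{\Phi(\sigma_\omega(u),\omega):\omega\in\Omega,\ u\in X_\omega\}.
\]
The pairs with $e=0$ contribute $2^{k+t}$ points, and $|A|\le2^k/p_0\le\frac43\,2^{k+t}$. An element $(e,e')$ of $\Omega+\Omega$ has either $|e|\le d$, or $|e|,|e'|\le2d$. Since $|A+A|\le2^k|\Omega+\Omega|$, the doubling bound follows.

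A uniform point of $A$ corresponds to a uniform pair $(\omega,u)$ with $u\in X_\omega$. A given $\omega\in\Omega$ occurs with probability $|X_\omega|/|A|\ge p(\omega)-p_02^{-k}$. As $|\Omega|p_0\le2^r$, the law of $\omega$ is within $(r\eta)^{d+1}+2^{r-k}$ of $p$.

Finally, $N$ independent pairs $(\omega_i,u_i)$ are distinct except with probability at most $N^22^{-k-1}$. Given any distinct pairs, the values $\sigma_{\omega_i}(u_i)$ are jointly within $N^22^{-k-1}$ of independent uniform vectors. Adding these errors gives $\Delta(N)$.
\end{proof}

\begin{lemma}\label{lem:hybrid}
Suppose a circuit of size $T$ distinguishes $\mathcal D_N$ from $N$ uniform points with advantage at least $1/2$. Then a circuit of size $T+\poly(n,N)$ solves $\LPN$ with dimension $k$ and noise rate $\eta$ with advantage at least $1/(4r)$.
\end{lemma}

\begin{proof}
For $0\le a\le r+t$, form the $a$th hybrid by replacing the last $a$ coordinates of every point of $\mathcal D_N$ with fresh uniform bits. The first hybrid is $\mathcal D_N$ and the last is uniform. So the circuit distinguishes two consecutive hybrids with advantage at least $1/(4r)$. They differ in one coordinate. We turn each challenge sample $(x,b)$ into a point with first block $x$, in which all coordinates after that one are uniform.

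Suppose it is coordinate $j$ of the third block. We choose $F$ and the first $j-1$ rows of $F'$ ourselves. For each sample we draw $e$ and $e'_1,\dots,e'_{j-1}$, and compute the earlier coordinates. In coordinate $j$ we put $b$ if $e\ne0$, and a fresh uniform bit if $e=0$. The bits of $e'$ are independent given $e$. So $\LPN$ samples produce one hybrid, with the secret as row $j$ of $F'$, and uniform samples produce the other.

Suppose instead that it is coordinate $j$ of the second block. The third block is then uniform in both hybrids, so we need not know whether $e=0$. We generate the first $j-1$ coordinates of the second block ourselves and put $b$ in coordinate $j$.

In both cases, our random choices can be fixed by averaging.
\end{proof}

\subsection{Sample and time lower bounds}

\begin{lemma}\label{lem:reduction}
Let $r\ge2$ and $M=\lfloor2^{r/2-1}\rfloor$. Suppose an algorithm with time $T$, $N$ samples and $q$ queries finds an $M$-cover of each set $A$ of Lemma~\ref{lem:sets} with probability at least $2/3$. Put $N'=N+(q+4)(M+1)$, and suppose $\Delta(N')\le1/10$. Then a circuit of size $2^q\poly(n,T,N')$ solves $\LPN$ with dimension $k$ and noise rate $\eta$ with advantage at least $1/(4r)$.
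\end{lemma}

\begin{proof}
Given $N'$ points, run the algorithm for $T$ steps on the first $N$, once for each of the $2^q$ sequences of query answers, with the same random coins. Split the other points into $q+4$ groups of size $M+1$. Accept if some output $V$ has codimension at least $r$ and every group contains two samples congruent modulo $V$.

Suppose the points are samples from $A$. With probability at least $2/3$, the run with the correct answers returns an $M$-cover. It has codimension at least $r$, since $|A|<2^{k+t+1}$. By the pigeonhole principle, the test then accepts.

Suppose the points are uniform. For a fixed $V$ of codimension at least $r$, a group contains a congruent pair with probability at most $M^22^{-r}\le1/2$. The groups are independent of each other and of the outputs, so the test accepts with probability at most $2^q2^{-q-4}=1/16$.

By Lemma~\ref{lem:sets}, the test distinguishes $\mathcal D_{N'}$ from uniform with advantage at least $2/3-1/10-1/16>1/2$. Fix its coins by averaging, and apply Lemma~\ref{lem:hybrid}.
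\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In both parts we take $k=n-r-t$ and $\eta=k^{-\beta}$.

(a) Take $t=r=\lfloor dK^{1/d}/6\rfloor$. This is a constant, so \eqref{eq:eta} holds for large $n$. By \eqref{eq:r}, the sets of Lemma~\ref{lem:sets} have doubling at most $K/2+1\le K$, and a $2^{dK^{1/d}/15}$-cover is a $\lfloor2^{r/2-1}\rfloor$-cover. If $N=o(n^{\beta(d+1)})$ and $q=0$, then $\Delta(N')=o(1)$. Lemma~\ref{lem:reduction} would then give polynomial-size circuits with constant advantage, contrary to the assumption.

(b) Choose $0<\theta\le1/2$ with $(e/(2\theta))^{2\theta}\le2^{1/(10C)}$, and take
\[
t=0,\qquad r=\lceil2C\log K\rceil+2,\qquad d=\lfloor\theta r\rfloor,\qquad\kappa=\min(\beta,\gamma)/3.
\]
Choose $K_0\ge4$ so that $K\ge K_0$ implies $r\ge8/(\beta\theta)$. Then $d\ge1$ and $K^C\le2^{r/2-1}$. Since $r\le5C\log K$, the sets of Lemma~\ref{lem:sets} have doubling at most
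\[
2\binom r{\le2d}\le2\cdot2^{r/(10C)}\le2\sqrt K\le K.
\]
As $r=O(n^\kappa)$, for large $n$ we have $r\eta\le n^{-\beta/2}$, and \eqref{eq:eta} holds.

Suppose the algorithm runs in time $T\le n^{\beta\theta r/4}$ and makes $q\le n^\gamma/2$ queries. For large $n$ we have $N'\le T+n2^r\le2n^{\beta\theta r/4}$, whereas $(r\eta)^{d+1}\le n^{-\beta\theta r/2}$. Hence
\[
\Delta(N')\le2n^{-2}+2^{O(r\log n)-k}=o(1).
\]
Lemma~\ref{lem:reduction} gives a circuit of size $2^{n^\gamma/2+O(r\log n)}\le2^{k^\gamma}$ with advantage at least $1/(4r)\ge1/k$, contrary to the assumption. So $T>n^{\beta\theta r/4}\ge n^{c\log K}$ with $c=\beta\theta/2$.
\end{proof}

\end{document}
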